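# Exact Lyapunov exponents for a non-directed random walk in a planar beta environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the quenched Lyapunov exponent, in every direction, of a random walk in a static planar random environment that can reach every site from every other. The transition probabilities are independent beta variables, and a random lozenge tiling prescribes the admissible steps. A frozen tiling gives the directed beta walk. Under a small bias $\delta$ the exponent has order $|\delta|/\log(1/|\delta|)$, with an explicit constant. The proof determines the law of the spectral curve of the walk on a torus and solves the resulting variational problem of Monge–Ampère type.

## 1. Introduction

We study a planar random walk in a random environment (RWRE) that is exactly solvable although it is not directed. Our results (i) give the exponential decay rate of quenched hitting probabilities in closed form, (ii) exhibit the logarithmic correction expected at small bias in two dimensions, and (iii) identify the free energy of the tilted walk on a large torus.

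The first two results follow from the third. Solvability of directed models rests on harmonic functions with independent increments, built one square at a time. That construction is unavailable when the walk makes loops. We replace it by an identity in distribution for the whole spectral curve.

### 1.1. Lyapunov exponents and exact solvability

Let $H_x$ be the hitting time of $x$. The quenched Lyapunov exponent is the homogeneous function $\gamma$ such that
$$P_0^\omega(H_x<\infty)=e^{-\gamma(x)+o(|x|)}.$$
Zerner [24] proved its existence for i.i.d. environments and based the quenched large deviation theory on it and its killed versions. For a directed walk, $\gamma$ is the quenched rate function.

Barraquand and Corwin [3] solved the directed walk on $\mathbb Z^2$ in a beta environment. Balázs, Rassoul-Agha and Seppäläinen [2] constructed its stationary harmonic functions, derived the digamma formula for its rate function from them, and proved the wandering exponent $2/3$. General directed models have since been studied in depth (see for example [13]), but without formulas.

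In static Dirichlet environments, Sabot's time reversal [21] gives exact identities. Sabot and Tournier [22] computed the rate function in dimension one. We know of no earlier formula for $\gamma$ for a non-directed walk in an environment that is random in both coordinates of the plane.

Dimension two is marginal for static RWRE. Derrida and Luck [5] and Fisher [9] predicted logarithmic corrections there, in particular in the response to a small bias. Corollary 2.3 is an exact instance.

Our environment is stationary and mixing but not i.i.d., because the tiling is correlated. Its three beta parameters must sum to one. We do not treat fluctuation exponents or the killed walk.

The main inputs are the theory of dimers and Harnack curves [16, 17] and the integrability of the dimer model [11, 12]. Several ideas also have precedents:

- The passage from the walk to a dimer model is a form of the T-graph construction of Kenyon and Sheffield [18].
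- Duits and Van Peski [7] connected a different disordered dimer model to directed solvable polymers.
- Our functional deforms the one behind Abreu's equation [1], which Donaldson [6] linearized following Joyce. Entropy functionals of Hessians also govern random hives [19].
- The change of variables in Section 4 is a version of the conformal map of Claeys and Wang [4].

### 1.2. Beta RWRE on a lozenge tiling

Let $\mathbb L=\{x\in\mathbb Z^3:x_1+x_2+x_3=0\}$ be the triangular lattice. A *tiling* is a map $\iota:\mathbb L\to\{1,2,3\}$ such that $x\mapsto x-e_{\iota(x)}$ is a bijection onto $\mathbb L-e_1$. This is a perfect matching of the honeycomb graph. Equivalently, it is a lozenge tiling with one lozenge, of *type* $\iota(x)$, for each site $x$.

From $x$ the walk has two admissible steps,
$$x\longrightarrow x-e_{\iota(x)}+e_j,\qquad j\ne\iota(x).$$
We call this a *$j$-step* and write $\omega_j(x)$ for its probability. Exactly one $j$-step enters $x$ for each $j\neq\iota(x)$. Successive $j$-steps form disjoint oriented *$j$-lines*, along which $x_j$ increases. So the walk moves on three families of one-way streets and picks one of two streets at each crossing.

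Let $\Delta=\{s\in\mathbb R_+^3:s_1+s_2+s_3=1\}$, with relative interior $\Delta^\circ$. Fix
$$\alpha,m\in\Delta^\circ,\qquad \delta=\alpha-m\ne0 .$$
The law $\mathbb P$ of the environment is defined in two stages.

1. The tiling has the ergodic Gibbs law of uniform lozenge tilings in which type $j$ has density $m_j$ [17]. This law is determinantal, mixing, and continuous in $m$.
2. Given the tiling, the sites are independent. If $\{j,k\}$ is the complement of $\iota(x)$, then $\omega_j(x)=1-\omega_k(x)\sim\mathrm{Beta}(\alpha_j,\alpha_k)$.

Put weight $\alpha_j$ on each $j$-step. These weights have zero divergence, and their mean flux per site is the *bias* $\delta$. The frozen tiling $\iota\equiv3$ gives the model of [2, 3] with parameters $(\alpha_1,\alpha_2)$. Under $\mathbb P$ the walk is irreducible (Lemma 6.1).

*Notation and conventions.* Indices are taken modulo 3, $\mathbf 1=(1,1,1)$, and $\mathrm i=\sqrt{-1}$. Tilts $\theta\in\mathbb R^3/\mathbb R\mathbf 1$ have coordinates $(\theta_1-\theta_3,\theta_2-\theta_3)$. Points $s\in\Delta$ have coordinates $(s_1,s_2)$, so $\Delta$ has area $1/2$. In these coordinates $a^\perp=(-a_2,a_1)$ and $a\wedge a'=a_1a_2'-a_2a_1'$.

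For convex $\phi$, we write $\partial\phi$ for the subdifferential and $\mathrm{MA}_\phi(E)=|\partial\phi(E)|$ for the Monge–Ampère measure on $\Delta^\circ$. Its absolutely continuous part is $\det D^2\phi\,ds$, where $D^2\phi$ is the almost everywhere defined Hessian. Constants $c,C$ change from line to line.

## 2. Results for the non-directed beta RWRE

### 2.1. The Lyapunov exponent

Place $\xi_1,\xi_2,\xi_3$ counterclockwise on the unit circle so that the open arc $I_j$ from $\xi_{j+1}$ to $\xi_{j+2}$ has length $2\pi\alpha_j$. Let $\zeta$ be the unique point of the unit disk from which each $I_j$ has harmonic measure $m_j$. Equivalently,
$$\pi(m_j-\alpha_j)=a_{j+2}-a_{j+1},\qquad a_j=\arg(1-\zeta/\xi_j).\tag{2.1}$$
Since $m\neq\alpha$, we have $\zeta\ne0$. Put $b=-\log|\zeta|$ and
$$\Theta_j(v)=-2\operatorname{Re}\int_0^\infty\frac{\zeta}{\xi_je^{y}-\zeta}\,\frac{dy}{y+b+\mathrm iv},\qquad v\in\mathbb R,\qquad\Theta(\infty)=0.\tag{2.2}$$

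**Theorem 2.1.** *The closed curve $\Theta$ is the boundary of a compact, strictly convex set $\mathcal O$ of tilts with nonempty interior. Let*
$$\gamma(x)=\max_{v\in\mathbb R\cup\{\infty\}}\Theta(v)\cdot x .$$
*Then $\mathbb P$-almost surely*
$$\log P_0^\omega(H_x<\infty)=-\gamma(x)+o(|x|)\qquad\text{as }|x|\to\infty\text{ in }\mathbb L .$$
*The function $\gamma$ is continuously differentiable away from $0$. It vanishes exactly on the ray $\mathbb R_+\delta$.*

**Remark 2.2** (The directed limit). Let $\zeta$ tend to a point of $I_3$, so that $m\to e_3$. Let $2\pi\lambda_0$ be the clockwise distance from that point to $\xi_1$, and put $\lambda=\lambda_0+v/2\pi$ for $v>0$. By the Abel–Plana formula,
$$\Theta_1-\Theta_3\to\psi_0(\lambda)-\psi_0(\lambda+\alpha_2),\qquad\Theta_2-\Theta_3\to\psi_0(\lambda+\alpha_1+\alpha_2)-\psi_0(\lambda+\alpha_2),$$
where $\psi_0$ is the digamma function. This is the gradient of the rate function in [2, 3]. Negative $v$ gives points on its other branch.

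### 2.2. Small bias

Let $T$ be the area of the triangle $\xi_1\xi_2\xi_3$ and put $\hat x=\sum_jx_j\xi_j$. In the Euclidean norm $\|x\|=|\hat x|/\sqrt{2T}$, the lattice $\mathbb L$ has one site per unit area.

**Corollary 2.3.** *Fix $\alpha$ and let $m\to\alpha$. Uniformly in $x$,*
$$\gamma(x)=\frac{\pi\big(\|\delta\|\,\|x\|-\langle\delta,x\rangle\big)}{\log(1/\|\delta\|)}+O\Big(\frac{\|\delta\|\,\|x\|}{\log^2\|\delta\|}\Big).$$

For comparison, standard Brownian motion with drift $\delta$ has exponent $\|\delta\|\|x\|-\langle\delta,x\rangle$.

### 2.3. Free energy

Let $\mathcal C$ be the set of continuous convex functions $\phi\ge0$ on $\Delta$ with $\phi(m)=0$ and $\det D^2\phi\ge\pi^2$ almost everywhere. Define
$$J(\phi)=\int_\Delta\log(\det D^2\phi-\pi^2)\,ds-\sum_j\alpha_j\phi(e_j).$$
If $0\le\phi\le M$, the bound on the gradient gives
$$\mathrm{MA}_\phi\{\operatorname{dist}(\cdot,\partial\Delta)\ge\varepsilon\}\le CM^2\varepsilon^{-2}.\tag{2.3}$$
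Hence $J$ is well defined, with values in $[-\infty,\infty)$.

**Theorem 2.4.** *The curve $\Theta$ bounds a set $\mathcal O$ as described in Theorem 2.1, and $\theta\cdot\delta\le0$ on $\mathcal O$. The functional $J$ has a unique maximizer $\sigma_*$ in $\mathcal C$. It satisfies $\partial\sigma_*(m)=\mathcal O$ and*
$$\mathrm{MA}_{\sigma_*}=(\pi^2+1/G)\,ds+|\mathcal O|\,\delta_m$$
*for a positive function $G$ with $\log G\in L^1(\Delta)$. Here $\delta_m$ is the unit mass at $m$.*

Let $\mathbb T=\mathbb L/d\mathbb L$ and $N=d^2$. For $m_d\in\Delta^\circ\cap d^{-1}\mathbb Z^3$, define $\mathbb P_d$ as in Section 1.2, using a uniform tiling of $\mathbb T$ with type frequencies $m_d$. Fix a sequence of pairs $(d,m_d)$ such that
$$m_d\to m,\qquad\mathbb P_d\to\mathbb P\text{ locally},\qquad\text{each positive integer eventually divides }d\text{ and }dm_d.\tag{2.4}$$
Such a sequence exists by [17, Theorem 2.1], applied to rational approximations of $m$, and a diagonal argument.

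Let $P_\theta$ be the transition matrix on $\mathbb T$ with each step $z$ weighted by $e^{\theta\cdot z}$. Its characteristic determinant $\det(I-P_\theta)$ is a linear combination of the exponentials $e^{\theta\cdot x}$, $x\in d\mathbb L$. Let $\mathcal Z(\theta)$ be the same combination with the coefficients replaced by their absolute values.

**Theorem 2.5.** *For each $\theta$, in $\mathbb P_d$-probability,*
$$\frac1N\log\frac{\mathcal Z(\theta)}{\mathcal Z(0)}\longrightarrow F(\theta):=\max_{s\in\Delta}\{\theta\cdot(s-m)-\sigma_*(s)\}.$$

Note that $F\geq0$ and $\{F=0\}=\mathcal O$. Section 3 finds the law of the spectral curve. Theorems 2.4 and 2.5 are proved in Sections 4 and 5, and the remaining results in Section 6.

## 3. The spectral curve

### 3.1. Spanning forests

For nonempty $S\subset\mathbb T$, let $D(S)$ be the determinant of $I-P_0$ restricted to $\mathbb T\setminus S$. Put $D_0=D(\{0\})$. The number $D(S)$ is the total weight of spanning forests rooted in $S$, and
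$$\frac{D(S\cup\{x\})}{D(S)}=\frac1{P_x^\omega(H_S<H_x^+)}\qquad(x\notin S),\tag{3.1}$$
where $H_x^+$ is the return time. This ratio is at least one and decreases as $S$ grows.

Choose one outgoing step at each site. Let $w$ be the product of their probabilities, and let $[\mathsf C]\in d\mathbb L$ denote the homology class of a cycle $\mathsf C$. Forman's formula [10] states that
$$\det(I-P_\theta)=\sum w\prod_{\mathsf C}\big(1-e^{\theta\cdot[\mathsf C]}\big).$$
Disjoint noncontractible cycles have classes $\pm\varpi$ for one primitive $\varpi$. Thus $e^{k\theta\cdot\varpi}$ always occurs with sign $(-1)^k$, and
$$\mathcal Z(\theta)=\sum w\prod_{\mathsf C}\big(1+e^{\theta\cdot[\mathsf C]}\big),\tag{3.2}$$
where the sum is over choices with no contractible cycle. Write $\mathsf v=\nabla_\theta\det(I-P_\theta)|_{\theta=0}$.

**Lemma 3.1.**

(a) *If $S\ni0$ is connected in the triangular lattice, then $\mathbb E_d\log(D(S)/D_0)\le C|S|$.*

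(b) *With probability tending to one, $D(\{x,y\})\le d^{Cd}D(\{y\})$ for all $x,y$.*

(c) *For every tiling of $\mathbb T$, $\mathsf v\ne0$ almost surely. Under $\mathbb P_d$, both $\log|\mathsf v|$ and $\log\mathcal Z(0)$ equal $\log D_0+o(N)$ in probability.*

*Proof.* Condition on the tiling. Two lattice neighbors are joined by at most two steps if orientation is ignored. The graph of steps is therefore connected. Its in-degrees equal its out-degrees, so it is strongly connected.

Sabot's lemma [21, Lemma 1] says that the time reversal $\check\omega$ of a Dirichlet environment with divergence-free weights is Dirichlet with the reversed weights. If $x\to y$ is a step, then $P_x^\omega(H_y<H_x^+)\ge\omega(x,y)$. If $y\to x$ is a step, this probability is at least that of returning to $x$ through $y$, which is $\check\omega(x,y)$. Both lower bounds are beta variables.

For (a), enlarge $S$ to a set of at most $2|S|$ sites connected by steps, and add its sites one at a time in (3.1). For (b), do the same along a path from $y$ to $x$. With probability tending to one, all $\omega$ and $\check\omega$ exceed $d^{-C}$.

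For (c), let $\mathsf C$ be a shortest line. It is a noncontractible cycle. Choose a unit vector $e$ with $|e\cdot[\mathsf C]|\ge1$. The quantity $e\cdot\mathsf v$ is affine in the beta variable at each site of $\mathsf C$. If these variables force the walk along $\mathsf C$, then $\det(I-P_\theta)=(1-e^{\theta\cdot[\mathsf C]})D(\mathsf C)$. So the maximum $M$ of $|e\cdot\mathsf v|$ over these variables is at least $D(\mathsf C)$.

For affine $f$ and a beta variable $W$,
$$\mathbb E\log|f(W)|\ge\log\max_{[0,1]}|f|-C.$$
Applying this to one variable at a time gives $\mathbb E\log(M/|e\cdot\mathsf v|)\le C|\mathsf C|$. In particular $\mathsf v\neq0$ almost surely.

Under $\mathbb P_d$, the 1-lines are disjoint parallel cycles with total class $N(e_1-m_d)$. By (2.4) their number tends to infinity, so $|\mathsf C|=o(N)$. Markov's inequality and (b) give $\log|\mathsf v|\ge\log D_0-o(N)$.

In the other direction, $|\mathsf v|\le CN\mathcal Z(0)$. Let $S$ be the union of two closed straight lattice lines through $0$. It meets every noncontractible cycle, so (3.2) gives $\mathcal Z(0)\le2^{|S|}D(S)$. Now apply (a). ∎

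### 3.2. Harnack curves

Consider a second honeycomb graph on the torus. Its black vertices are $u\in\mathbb L-e_1$, and $u$ is joined to the white vertices $u-e_j$. Its faces are indexed by $x\in\mathbb T$. For real edge weights $c_j(u)\ne0$, set
$$(K_\theta f)(u)=\sum_je^{\theta_j}c_j(u)f(u-e_j),\qquad Q(\theta)=\det K_\theta .$$
The function $Q$ is a homogeneous polynomial of degree $d$ in the variables $e^{d\theta_j}$. When $Q$ is evaluated at a tilt, we take $\theta_3=0$.

A gauge transformation multiplies the three weights at a vertex by a nonzero number. Let $\mathcal X$ be the set of gauge classes for which all the face products
$$\prod_j\frac{c_{j+1}(x-e_j)}{c_{j+2}(x-e_j)}\tag{3.3}$$
are positive. It consists of four copies of the space of positive weights modulo gauge. The copies differ by the signs of the variables $e^{d\theta_j}$.

Define the Ronkin function and the surface tension by
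$$R(\theta)=\frac1N\int_{[0,2\pi]^2}\log|Q(\theta+\mathrm i\varphi)|\,\frac{d\varphi}{4\pi^2},\qquad\sigma(s)=\sup_\theta\{\theta\cdot s-R(\theta)\}.$$
Then $\sigma(e_j)=-N^{-1}\sum_u\log|c_j(u)|$. By Mahler's inequality,
$$e^{NR(\theta)}\le\text{the sum of the absolute values of the terms of }Q(\theta)\le4^de^{NR(\theta)}.\tag{3.4}$$
We use three known results.

**(H1)** ([17, Sections 3 and 5], [16, Sections 2.2 and 3.1].) The curve $Q=0$ is a Harnack curve. The components of the complement of its amoeba have disjoint closures. Each boundary point of the amoeba comes from exactly one real point of the curve. The closed bounded components, called *holes*, are the sets $\mathcal O_k=\partial\sigma(k)$ for $k\in\Delta^\circ\cap d^{-1}\mathbb Z^3$. Since $\det D^2R=\pi^{-2}$ inside the amoeba,
$$\mathrm{MA}_\sigma=\pi^2ds+\frac1N\sum_kA_k\delta_k,\qquad A_k=N|\mathcal O_k|.\tag{3.5}$$
On $\partial\Delta$, the function $\sigma$ is linear between consecutive points of $d^{-1}\mathbb Z^3$. Its $3d$ slopes there are the positions of the tentacles of the amoeba. They are linear functions of the $\log|c_j(u)|$.

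**(H2)** ([16, Theorem 3 and Section 4].) Positive weights modulo gauge correspond bijectively to the following data: a Harnack curve of degree $d$, an ordering of its tentacles, and one point $(z_k,z'_k)$ on each compact oval. Modulo translations of $\theta$, the tentacle positions $t\in\mathbb R^{3d-3}$ and the areas $A_k\ge0$ are global coordinates for curves with ordered tentacles.

**(H3)** ([11, Theorem 1.1].) The Goncharov–Kenyon Poisson bracket [12] is constant in logarithmic coordinates, and its symplectic leaves are obtained by fixing the tentacles. The bijection in (H2) carries its symplectic form to $\sum_kd\log z_k\wedge d\log z'_k$.

**Lemma 3.2.** *Haar measure on positive weights, modulo gauge and translations of $\theta$, projects to a constant multiple of $dt\,dA$.*

*Proof.* The bracket is constant, so Haar measure is a multiple of $dt$ times Liouville measure on the leaves. By (H2), the level sets of $A$ in a leaf are products of ovals. By (H3), the symplectic form has the primitive $\sum_k\log|z_k|\,d\log|z_k'|$. Its period over the $k$th oval is $\pm A_k$. So the $A_k$ are action variables, and Liouville measure projects to $dA$. ∎

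### 3.3. The law of the curve

Given an environment and $u=x-e_{\iota(x)}$, put
$$\ell_{\iota(x)}(u)=-1,\qquad\ell_j(u)=\omega_j(x)\quad(j\ne\iota(x)).$$
Take these as the weights $c_j(u)$. Let $Q_{t,A}$ be the polynomial with coordinates $(t,A)$ and $\sigma(e_1)=\sigma(e_2)=\sigma(e_3)=0$, with signs chosen so that it vanishes on $\partial\mathcal O_{m_d}$.

**Theorem 3.3.** *We have $Q(\theta)=\pm e^{N\theta\cdot m_d}\det(I-P_\theta)$. Under $\mathbb P_d$, the polynomial $Q$ is a multiple of $Q_{t,A}(\vartheta+\cdot)$, where $(t,A,\vartheta)$ has the law*
$$\frac1{\mathcal N_d}\,\frac{e^{N\vartheta\cdot\alpha}}{|\nabla Q_{t,A}(\vartheta)|}\,|d\vartheta|\,dt\,dA,\qquad\vartheta\in\partial\mathcal O_{m_d}.\tag{3.6}$$
*Here $|d\vartheta|$ is arc length and $\mathcal N_d$ is the normalizing constant.*

*Proof. Step 1: the determinant.* On functions of $u$, let $L_j$ be multiplication by $\ell_j$. Let $T_j$ be $e^{\theta_j}$ times the shift by $e_j-e_3$. After relabeling, $K_\theta^{\mathsf T}=\sum_jT_jL_j$. The matrix $\sum_jL_jT_j$ is $I-P_\theta$ with its rows permuted and multiplied by $-e^{\theta_{\iota(x)}}$.

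Put $B_j=T_j-T_3$. Since $\sum_jL_j=0$, these two matrices are $B_1L_1+B_2L_2$ and $L_1B_1+L_2B_2$. The $L_j$ commute with each other, and so do the $B_j$. For generic $\theta$ we can factor out $L_1$ and $B_1$. The identity $\det(I+XY)=\det(I+YX)$ then shows that the determinants agree.

*Step 2: signs.* Consider any nonzero weights with $\sum_j\ell_j(u)=0$ for all $u$. At each $u$, one entry $\ell_j(u)$ differs in sign from the other two. Say that $u$ *selects* $u+e_j$.

The $j$th factor in (3.3) is positive exactly when $x-e_j$ selects $x$. So (3.3) is positive exactly when $x$ is selected once or three times. There are $N$ selections and $N$ sites. Hence the weights belong to $\mathcal X$ if and only if the selections form a tiling.

*Step 3: change of variables.* On $\mathcal X$ consider the measure
$$\delta_0(\det K_0)\prod_{u,j}|c_j(u)|^{\alpha_j}\,d\log|c_j(u)|,\tag{3.7}$$
where $\delta_0(f)$ denotes the Leray measure on $\{f=0\}$. This expression is gauge invariant because $\sum_j\alpha_j=1$.

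The polynomial $\det K_0$ is irreducible, because the graph is connected and each edge lies in a perfect matching. Each column has a cofactor that is a nonzero polynomial of lower degree. So outside a null set, $\ker K_0$ is spanned by one vector $\psi$ with no zero entry.

Set $\psi=1$ at one white vertex. Solving $N-1$ of the equations $K_0\psi=0$ for the other entries gives
$$\delta_0(\det K_0)=\int\prod_u\delta_0\big((K_0\psi)(u)\big)\prod d\psi .$$
Substitute $\ell_j(u)=c_j(u)\psi(u-e_j)$ and use $\sum_j\alpha_j=1$ again. Then (3.7) becomes
$$\prod_u\Big[\delta_0\Big(\sum_j\ell_j(u)\Big)\prod_j|\ell_j(u)|^{\alpha_j}\,d\log|\ell_j(u)|\Big]\prod d\log|\psi| .$$
The last factor is Haar measure of the gauge group at the white vertices. Use the gauge at $u$ to make the entry of exceptional sign equal to $-1$. The bracket becomes $\omega^{\alpha_j-1}(1-\omega)^{\alpha_k-1}d\omega$.

By Step 2, (3.7) is therefore the sum over all tilings of products of unnormalized beta densities. The normalizations depend only on the type frequencies. So the part with frequencies $m_d$ is a multiple of $\mathbb P_d$.

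*Step 4: locating the origin.* Take a tiling with frequencies $m'$. By Lemma 3.1(c), $\nabla Q(0)\ne0$ almost surely. Hence $0$ is a boundary point of the set of tilts where the Perron eigenvalue of $P_\theta$ is less than one.

By Step 1, this set lies in the complement of the amoeba, and $\nabla R=m'$ on it. By (H1), $m'=m_d$ if and only if $0\in\partial\mathcal O_{m_d}$. In that case the condition $Q(0)=0$ selects one of the four copies in $\mathcal X$.

Finally, split Haar measure into the translation $\vartheta$ and the quotient. The product of powers in (3.7) becomes $e^{N\vartheta\cdot\alpha}$. The Leray measure becomes $|d\vartheta|/|\nabla Q_{t,A}|$. Lemma 3.2 gives (3.6). ∎

## 4. Solution of the variational problem

We construct the graph of $\nabla\sigma_*$ as a parametrized surface and then verify optimality.

### 4.1. The surface

Let $\beta(q)=(q-\mathrm i)/(q+\mathrm i)$, and let $\Sigma$ be the annulus $\{p:|\zeta|<|\beta(p)|<1\}$. Call $|\beta|\to|\zeta|$ its *outer end* and $|\beta|\to1$ its *inner end*. For $p\in\Sigma$ there are unique $\lambda\in\mathbb R/\mathbb Z$ and $G>0$ such that
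$$Z(q)=\beta(q)\,e^{2\pi\mathrm i\lambda+\mathrm igq},\qquad g=2\pi^2G,$$
satisfies $Z(p)=\zeta$. Put $\kappa^2=\pi^2+1/G$ and $r_j=Z/(\xi_j-Z)$. Define
$$\eta_j=-\frac2\pi\operatorname{Re}\int_p^{\mathrm i\infty}\frac{r_j\,dq}{1+q^2},\qquad\theta_j=-2\operatorname{Re}\int_p^{\mathrm i\infty}\frac{q\,r_j\,dq}{1+q^2},\qquad s_j=m_j+\eta_{j+2}-\eta_{j+1}.\tag{4.1}$$
The integrands are holomorphic in the upper half-plane, because $|Z|<1$ and $Z(\mathrm i)=0$. So $s$ and $\theta$ are real-analytic on $\Sigma$.

**Lemma 4.1.** *Except at one point $p_*$, the pair $(\lambda,G)$ gives local coordinates on $\Sigma$, and*
$$s_G=\theta_\lambda^\perp,\qquad\theta_G=\kappa^2s_\lambda^\perp.\tag{4.2}$$

*Proof.* Let $\Phi=(2\pi\mathrm i)^{-1}\log Z$, so that $\Phi'=\pi G+\frac1{\pi(1+q^2)}$. The relation $Z(p)=\zeta$ gives
$$\Phi'(p)\,dp+d\lambda+\pi p\,dG=0.$$
So the coordinates degenerate only where $\Phi'(p)=0$. This forces $p=\mathrm iy$, where $y>1$ is a critical point of $(b+\log\frac{y-1}{y+1})/y$. There is one such point, since the numerator is strictly concave.

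For a function $f(q)$, put
$$\langle f\rangle=\int_p^{\mathrm i\infty}f\,\partial_\lambda r_j\,dq+\frac{f(p)\,r_j(p)}{\Phi'(p)}.$$
Then $\partial_\lambda\int fr_j\,dq=\langle f\rangle$ and $\partial_G\int fr_j\,dq=\langle\pi qf\rangle$. This gives $\partial_G\eta_j=\partial_\lambda\theta_j$.

Also $\langle\Phi'\rangle=0$, because $\Phi'\partial_\lambda r_j=\partial_qr_j$. The identity
$$\frac{\pi^2q^2+\kappa^2}{1+q^2}=\frac{\pi\Phi'}{G}$$
then gives $\partial_G\theta_j=-\kappa^2\partial_\lambda\eta_j$. These two relations imply (4.2). ∎

**Lemma 4.2** (Outer end). *Near the outer end, $(\lambda,G)$ identifies $\Sigma$ with a collar $\mathbb R/\mathbb Z\times(0,\varepsilon)$. Let $G\to0$.*

(a) *If $e^{2\pi\mathrm i\lambda}\in I_j$, then $s\to e_j$ and $\theta$ stays bounded, locally uniformly in $\lambda$.*

(b) *If $e^{2\pi\mathrm i\lambda}\to\xi_j$, then all limit points of $s$ lie on the side $\{s_j=0\}$ of $\Delta$.*

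*Proof.* The collar exists because $\Phi'\neq0$ when $G=0$. Use $dq/(1+q^2)=\pi\,d\Phi-\pi^2G\,dq$ and (2.1) to write
$$s_j=\alpha_j+\hat\eta_{j+2}-\hat\eta_{j+1},\qquad\hat\eta_j=\frac g\pi\operatorname{Re}\int_p^{\mathrm i\infty}r_j\,dq .$$
Integrate from $p$ to $\mathrm i$ and then along $q=\mathrm iy$. Write $e^{2\pi\mathrm i\lambda}=\xi_je^{\mathrm i\varphi}$ with $0\le\varphi<2\pi$, and put $\rho=\frac{y-1}{y+1}e^{-gy}$. Then
$$\hat\eta_j=O(G)-\frac g\pi\int_1^\infty\frac{\rho\sin\varphi}{1-2\rho\cos\varphi+\rho^2}\,dy .$$
The modulus of the integrand increases with $\rho$, and $\rho\le e^{-gy}$. Hence $|\hat\eta_j|\le\frac12+O(G)$. For $\varphi\ne0$, dominated convergence gives
$$\hat\eta_j\to-\frac1\pi\sum_{k\geq1}\frac{\sin k\varphi}k=\frac{\varphi-\pi}{2\pi}.$$
This proves the limit in (a). In case (b) it gives $s_j\to0$ and $s_{j+1}=\frac12+\hat\eta_j+o(1)$, as required.

Along the same contour,
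$$\theta_j=O(1)-2\int_2^\infty\operatorname{Re}r_j\,\frac{y\,dy}{y^2-1}.$$
In case (a), $\operatorname{Re}r_j=-\frac12+O(1-\rho)$ and $r_j=O(\rho)$. So $\operatorname{Re}(r_j-r_3)=O(\min\{y^{-1}+gy,\,e^{-gy}\})$. Therefore $\theta_j-\theta_3$ is bounded. ∎

**Lemma 4.3** (Inner end). *Put $w=-\mathrm igp$ and $L=|w+g|$. Where $|\beta(p)|\ge|\zeta|^{1/2}$,*
$$|s-m|\le C(1-|\beta(p)|^2),\qquad|\theta|\le C/L,\qquad|d\theta|\le CL^{-2}(|dw|+|dg|).\tag{4.3}$$
*The set of limit points of $\theta$ at the inner end is the curve $\Theta$.*

*Proof.* We have
$$\operatorname{Re}w=b+\log|\beta(p)|\in[b/2,b],\qquad1-|\beta(p)|^2=\frac{4g\operatorname{Re}w}{L^2}.\tag{4.4}$$
Substitute $q=\mathrm i(w+y)/g$. Then $\beta(q)=\frac{w+y-g}{w+y+g}$, and $Z=\zeta e^{-y}\beta(q)/\beta(p)$ satisfies $|Z|\le e^{-b/2}$. The two integrals in (4.1) become
$$\int_0^\infty\frac{\zeta e^{-y}}{\beta(p)(\xi_j-Z)}\cdot\frac{(-\mathrm ig,\ w+y)}{(w+y+g)^2}\,dy .$$
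The derivatives of $\beta(p)$ and $\beta(q)$ in $w$ and $g$ are $O(1/L)$. This proves (4.3).

Now approach the inner end. If $L\to\infty$, then $\theta\to0$. If $L$ stays bounded, then $g\to0$ by (4.4). Along a subsequence $w\to b+\mathrm iv$, and so $\theta\to\Theta(v)$. Each $v$ occurs, by letting $p\to\infty$ along the ray $\mathrm i(b+\mathrm iv)\mathbb R_+$. ∎

Add one point to $\Sigma$ at the inner end. The result is an open disk $\hat\Sigma$, to which $s$ extends continuously with value $m$. Call the added point and $p_*$ the *special points*.

**Lemma 4.4.** *The map $s:\hat\Sigma\to\Delta^\circ$ is a homeomorphism. Off the special points, $s_\lambda\wedge s_G>0$.*

*Proof.* We adapt the Radó–Kneser–Choquet argument. Let $f=e\cdot s$ and $f^*=e\cdot\theta^\perp$ for a planar vector $e\ne0$. By (4.2),
$$f^*_\lambda=f_G,\qquad f^*_G=-\kappa^2f_\lambda,\qquad f_{GG}+\kappa^2f_{\lambda\lambda}=0 .$$

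First, $f$ has no local extremum on $\hat\Sigma$. Off the special points this is the strong maximum principle. An extremum at a special point would be strict, so a closed regular level curve would surround it. The single-valued function $f^*$ would be strictly monotone along that curve, which is impossible.

Second, the three points $\xi_j$ can be ignored in the maximum principle for bounded subsolutions in the collar. Indeed, consider the diffusion with generator $\partial_G^2+\kappa^2\partial_\lambda^2$. The integral $\int\kappa^2dt$ is finite up to the time when $G$ hits $0$. Given the path of $G$, the exit value of $\lambda$ is Gaussian modulo one, so it has no atoms.

It follows that every component of $\{f>c\}$ borders an arc $I_j$ on which the boundary value of $f$ exceeds $c$. Otherwise $f$ would attain its supremum over that component. The same holds for $\{f<c\}$ with the inequality reversed. Each arc serves only one component, so $\{f\ne c\}$ has at most three components. It also follows that $s(\hat\Sigma)\subset\Delta^\circ$.

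Suppose $f$ has a critical point with value $c$ that is not special. Around it, $f-c$ has at least four sectors of alternating sign. If two sectors of equal sign belonged to the same component, a closed curve joining them would enclose a component of the opposite sign. So there are at least four components, a contradiction.

Since $e$ was arbitrary, the Jacobian of $s$ does not vanish off the special points. Its sign is constant by connectedness. By Lemma 4.2, $s$ is proper and has degree $+1$ for the orientation $d\lambda\wedge dG$. So the Jacobian is positive, and every point other than the images of the special points has exactly one preimage.

The preimage of a small punctured disk around one of these images is connected. It accumulates at every preimage of the center, and these preimages are finite in number. Hence the center also has exactly one preimage. ∎

### 4.2. The maximizer

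By (4.2), the form $\theta\cdot ds$ is closed. Its period around $m$ is zero, because $\theta$ is bounded there. Let $\sigma_*$ be its primitive on $\Delta^\circ$ with $\sigma_*(m)=0$. Again by (4.2),
$$s_\lambda\cdot\theta_\lambda=s_\lambda\wedge s_G>0,\qquad\theta_\lambda\wedge\theta_G=\kappa^2\,s_\lambda\wedge s_G .$$
So off two points, $D^2\sigma_*$ is positive definite with determinant $\kappa^2$. Thus $\sigma_*$ is strictly convex, and it is $C^1$ except at $m$.

Convexity gives $\sigma_*(s)\le\theta\cdot(s-m)$. By Lemma 4.2(a), $\sigma_*$ is bounded above along three curves tending to the vertices. So it is bounded, and it extends continuously to $\Delta$ [20, Theorem 10.3].

Put $\mathcal O=\partial\sigma_*(m)$. The minimizer of $\sigma_*(s)-\theta\cdot s$ depends continuously on $\theta$, and it equals $m$ exactly on $\mathcal O$. Hence the boundary of $\mathcal O$ is the set of limits of $\nabla\sigma_*$ at $m$. By Lemma 4.3 this set is the curve $\Theta$. In particular $0\in\partial\mathcal O$, and so $\sigma_*\in\mathcal C$.

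For $x\ne0$ with $x\cdot\mathbf 1=0$, the analytic function $\Theta(v)\cdot x$ is not constant. It is the real part of a Cauchy integral that is holomorphic in the lower half-plane and vanishes at infinity. If it were constant, that integral would vanish identically. Its density $\sum_jx_j\zeta/(\xi_je^y-\zeta)$ would then vanish too, which forces $x=0$.

So the curve $\Theta$ contains no segment. The set $\mathcal O$ is therefore strictly convex, with nonempty interior.

### 4.3. Verification

For symmetric matrices write $[X,Y]=X_{11}Y_{22}+X_{22}Y_{11}-2X_{12}Y_{12}$. Regard $G$ as a function on $\Delta^\circ\setminus\{m\}$.

**Lemma 4.5.** *For $\phi\in\mathcal C$,*
$$\int_\Delta G\,[D^2\phi,D^2\sigma_*]\,ds\le\sum_j\alpha_j\phi(e_j),$$
*with equality for $\phi=\sigma_*$.*

*Proof.* For smooth $\phi$, and for $\phi=\sigma_*$, the form
$$\Omega=G\,(\nabla\phi\wedge d\theta)+\phi\,d\lambda$$
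is smooth on $\Sigma$. By (4.2), $\nabla\phi\wedge\theta_\lambda=-\phi_G$. Hence
$$d\Omega=G\,[D^2\phi,D^2\sigma_*]\,ds_1\wedge ds_2 .$$
In the collar put $I(G)=\int_0^1\phi\,d\lambda$. The integral of $\Omega$ over the circle $G=\varepsilon$ is $I(\varepsilon)-\varepsilon I'(\varepsilon)$. By Lemma 4.2, $I(\varepsilon)\to\sum_j\alpha_j\phi(e_j)$. Because $I$ converges, $\varepsilon I'(\varepsilon)\to0$ along a sequence.

Stokes' theorem now gives equality in the lemma for every smooth convex $\phi$ that vanishes near $m$. For general $\phi\in\mathcal C$, take $(\phi-\varepsilon)^+$, dilate it slightly about $m$, and mollify. Along a suitable sequence the Hessians converge almost everywhere to $D^2\phi$. Fatou's lemma gives the inequality.

For $\phi=\sigma_*$, it remains to show that the integral of $\Omega$ over $|\beta(p)|=r$ tends to $0$ as $r\to1$. On this circle write $w=b'+\mathrm iv$ and $K=2b'/(1-r^2)$. By (4.4), $b'$ is constant and
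$$L^2=(g+b')^2+v^2=2Kg.$$
This is a circle of radius $O(K)$ in the $(v,g)$ plane. So $\oint(|dv|+|dg|)/L=O(\log K)$.

By (4.3), $0\le\sigma_*\le|\theta||s-m|\le C/(KL)$. Also $G\le CL^2/K$ and $2\pi\,d\lambda=dv-d\arg\beta(p)$. Combining these bounds with (4.3) gives $\oint|\Omega|=O(K^{-1}\log K)$, which tends to $0$. ∎

*Proof of Theorem 2.4.* The formula for $\mathrm{MA}_{\sigma_*}$ follows from Section 4.2. The equality in Lemma 4.5 reads
$$2\int_\Delta(1+\pi^2G)\,ds=\sum_j\alpha_j\sigma_*(e_j).$$
So $G\in L^1$. Together with (2.3), this gives $\log G\in L^1$.

For $X\ge0$ we have $[X,D^2\sigma_*]\ge2\kappa\sqrt{\det X}$, with equality only for multiples of $D^2\sigma_*$. The function $k\mapsto\log(k^2-\pi^2)$ is strictly concave. Therefore
$$\log(\det X-\pi^2)\le-\log G+G\,[X-D^2\sigma_*,D^2\sigma_*],$$
with equality only for $X=D^2\sigma_*$. Integrating and applying Lemma 4.5 gives $J(\phi)\le J(\sigma_*)$. The choice $\phi=\sigma_*-\theta\cdot(s-m)$ with $\theta\in\mathcal O$ then gives $\theta\cdot\delta\le0$.

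Suppose $J(\phi)=J(\sigma_*)$. Then $D^2\phi=D^2\sigma_*$ almost everywhere. The distributional Hessian of $\sigma_*$ is absolutely continuous, since the Hessian of a convex function in the plane has no atoms. So $\chi=\phi-\sigma_*$ is convex, with $\chi(m)=0$ and $\sum_j\alpha_j\chi(e_j)=0$.

Since $0\in\partial\phi(m)$, some $\theta\in\mathcal O$ satisfies $-\theta\in\partial\chi(m)$. Thus
$$0=\sum_j\alpha_j\chi(e_j)\ge-\theta\cdot\delta\ge0.$$
Strict convexity of $\mathcal O$ forces $\theta=0$. Then $\chi\ge0$ and $\chi$ vanishes at the vertices, so $\chi=0$. ∎

## 5. Concentration of the surface tension

For the polynomial $Q$ of Theorem 3.3, the origin lies in $\partial\sigma(m_d)$. Hence $\bar\sigma=\sigma-\sigma(m_d)\ge0$ and $R(0)=-\sigma(m_d)$. Put $\Gamma=|\nabla Q(0)|\,e^{-NR(0)}$. The density in (3.6) is
$$\mathcal N_d^{-1}\,\Gamma^{-1}\exp\Big\{-N\sum_j\alpha_j\bar\sigma(e_j)\Big\}.\tag{5.1}$$
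By (3.4), always $\Gamma\le e^{Cd}$. By (3.4) and Lemma 3.1(c), $\log\Gamma=o(N)$ in probability.

**Lemma 5.1.** $\liminf N^{-1}\log\mathcal N_d\ge J(\sigma_*)+\frac12$.

*Proof.* For $r<1$, let $\phi(s)=r^{-2}\sigma_*(m+r(s-m))$. Its Monge–Ampère measure is finite and has the form
$$(\pi^2+f)\,ds+r^{-2}|\mathcal O|\,\delta_m .$$
Also $J(\phi)\to J(\sigma_*)$ as $r\to1$.

Let $f_k$ be the average of $f$ over the square of side $1/d$ centered at $k$. Sample $A_k$, for $k\ne m_d$, as independent exponential variables with means $f_k$. Sample $A_{m_d}$ uniformly from $Nr^{-2}|\mathcal O|+[0,1]$.

We have $\sum f_k=O(N)$ and $\max f_k=o(N)$. By Chebyshev's inequality there are sets of probability at least $\frac12$ on which two things hold. The measures (3.5) have bounded mass and converge weakly to $\mathrm{MA}_\phi$, and $\sum A_k/f_k=N/2+o(N)$. By Jensen's inequality, these sets have Lebesgue measure at least
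$$\exp\Big\{N\Big(\tfrac12+\int\log f\,ds-o(1)\Big)\Big\}.$$

Restrict $t$ to lie within $1/d$ of the value given by linear interpolation of $\phi$ on $\partial\Delta$. This set has volume $e^{-O(d\log d)}$. Translate and rescale each $Q_{t,A}$ so that its surface tension $\sigma$ agrees with $\phi$ at the vertices. Then $\sigma\to\phi$ uniformly on $\partial\Delta$.

By the comparison principle and Alexandrov's estimate [8, Chapter 2], $\sigma$ is within $C\operatorname{dist}(\cdot,\partial\Delta)^{1/2}$ of the convex envelope of its boundary values. So every limit point solves the same Monge–Ampère Dirichlet problem as $\phi$. By uniqueness, $\sigma\to\phi$.

Every Hausdorff limit of $\partial\sigma(m_d)$ is a convex subset of $\partial\phi(m)=r^{-1}\mathcal O$ with the same area. So it equals $r^{-1}\mathcal O$. Since $0\in\partial\mathcal O$, the boundary of the hole eventually contains an arc of length $\varepsilon$ within distance $2\varepsilon$ of the origin.

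For marked points on this arc, $\bar\sigma(e_j)\le\phi(e_j)+C\varepsilon$. Integrate (5.1) over the sets just described. Then let $\varepsilon\to0$ and $r\to1$. ∎

*Proof of Theorem 2.5.* We have $R(0)\le\log2$. Each $\sigma(e_j)$ is an average of conditionally independent variables with bounded second moments. So there are $M<\infty$ and $\varepsilon_d\to0$ such that
$$E_d=\{\bar\sigma\le M,\ \Gamma\ge e^{-\varepsilon_dN}\}$$
has probability tending to one. On $E_d$, the hole $\mathcal O_{m_d}$ has bounded perimeter, and $t$ lies in a set of volume $e^{O(d\log d)}$.

Convex functions $\Delta^\circ\to[0,M]$ form a compact space under locally uniform convergence. We show that each $\phi\ne\sigma_*$ in this space has a neighborhood $\mathcal U$ with $\mathbb P_d(E_d,\ \bar\sigma\in\mathcal U)\to0$.

We may assume that $\phi(m)=0$ and that $\nu=\mathrm{MA}_\phi-\pi^2ds\ge0$. Otherwise a small neighborhood eventually contains no possible $\bar\sigma$. The continuous extension of $\phi$ then belongs to $\mathcal C$, so $J(\phi)<J(\sigma_*)$.

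Let $\chi$ be $\operatorname{dist}(\cdot,\partial\Delta)^3$ times a positive continuous function on $\Delta$. By (2.3), the integral of $\chi$ against the Monge–Ampère measure is continuous on our compact space. For small $\mathcal U$ and $\bar\sigma\in\mathcal U$, therefore,
$$\sum_k\chi(k)A_k\le N\Big(\int\chi\,d\nu+\varepsilon\Big),\qquad\bar\sigma(e_j)\ge\phi(e_j)-\varepsilon .$$
The second inequality holds because $\bar\sigma$ increases along rays from $m_d$.

The set $\{A\ge0:\sum\chi(k)A_k\le X\}$ has volume at most $e^X\prod_k\chi(k)^{-1}$. Hence (5.1) gives
$$\limsup\frac1N\log\big[\mathcal N_d\,\mathbb P_d(E_d,\ \bar\sigma\in\mathcal U)\big]\le\int\chi\,d\nu-\int\log\chi\,ds-\sum_j\alpha_j\phi(e_j)+2\varepsilon .$$
By Lusin's theorem, the infimum over $\chi$ of the first two terms is $\frac12+\int\log(d\nu/ds)\,ds$. So the right side can be made smaller than $J(\sigma_*)+\frac12$. Lemma 5.1 proves the claim.

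By compactness, $\bar\sigma\to\sigma_*$ locally uniformly in probability. These convex functions are uniformly bounded, so their Legendre transforms converge. That is,
$$R(\theta)-R(0)-\theta\cdot m_d\to F(\theta).$$
Now apply (3.4) and the first assertion of Theorem 3.3. ∎

## 6. Proofs of the results in the plane

### 6.1. A shape theorem

A tiling is the projection of a monotone stepped surface in $\mathbb R^3$. Let $n(x)$ be the center of the unit square above the lozenge $x$. Orient the surface so that a $j$-step from type $k$ to type $k'$ changes $n$ by $\frac12(e_k+e_{k'})\times e_j$. Then
$$x-\tfrac12e_{\iota(x)}=n(x)\times\mathbf 1+\text{const}.\tag{6.1}$$
The $j$-lines are the sets on which $n_j$ equals a given half-integer. Along such a line, $n_{j+1}$ is nondecreasing and $n_{j+2}$ is nonincreasing. Neither skips a half-integer.

Let $h=m\cdot n$. Along a straight lattice line, the increment of $h$ is, up to $O(1)$, a centered count of points of a discrete sine process. Such a count is distributed as a sum of independent Bernoulli variables [15]. Hoeffding's inequality gives
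$$\mathbb P\big(|h(x)-h(0)|\ge\varepsilon|x|\big)\le C_\varepsilon e^{-c_\varepsilon|x|}.\tag{6.2}$$
Put $\tau(x,y)=-\log P_x^\omega(H_y<\infty)$.

**Lemma 6.1.** *For $r\geq1$, with probability at least $1-Ce^{-cr}$, we have $\tau(x,y)\le Cr$ whenever $|x|,|y|\le r$.*

*Proof.* Normalize $|n(0)|\le1$. Choose a half-integer $k=O(r)$ so that $\mathcal T=\{z:\max_jn_j(z)\le k\}$ contains the ball of radius $r$. On $\mathcal T$, (6.1) gives $h(z)\le k+C-c|z|$. By (6.2), $\mathcal T$ lies in the ball of radius $Cr$ with the required probability.

The three lines $\{n_j=k\}$ meet $\mathcal T$ in segments that form a directed cycle. Following a line forward from $x$ reaches this cycle without leaving $\mathcal T$. So does following a line backward from $y$. Hence there is a path from $x$ to $y$ made of at most six line segments, each of length $O(r)$.

Given the tiling, the costs $-\log\omega$ along a segment are independent and have exponential tails. A union bound over the polynomially many segments completes the proof. ∎

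Kingman's theorem gives deterministic limits $\gamma_0(x)=\lim_k\tau(0,kx)/k$. The function $\gamma_0$ is subadditive and at most $C|x|$, so it extends to a sublinear function on the plane. Lemma 6.1, applied around $x$ with $r=\varepsilon|x|$, and Borel–Cantelli interpolate between finitely many rays. This gives
$$\tau(0,x)=\gamma_0(x)+o(|x|)\qquad\text{almost surely.}\tag{6.3}$$
The function $\gamma_0$ is the support function of
$$\mathcal K=\{\theta:\theta\cdot x\le\gamma_0(x)\text{ for all }x\}.$$

### 6.2. Identification of the exponent

**Lemma 6.2.** *If $\theta\in\mathcal K$, then $F(\theta)=0$.*

*Proof.* Let $S\ni0$ be a grid in $\mathbb T$ formed by two families of straight lattice lines with spacing $r$. Its complement carries no winding loop. Taking a Schur complement gives
$$\det(I-P_\theta)=D(S)\det(I-\Pi_\theta),$$
where $\Pi_\theta$ is the tilted transition matrix of the walk observed on $S$.

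Let $p_r(x,y)$ be the probability that the lifted walk reaches $y$ while staying within distance $Cr$ of $x$. Put
$$Y_r(x)=\max_y\{\theta\cdot(y-x)+\log p_r(x,y)\}\in[0,Cr].$$
For all complex tilts with real part $\theta$, row $x$ of $I-\Pi$ has $\ell^1$ norm at most $Cr^2e^{Y_r(x)}$. Cauchy's estimate for the coefficients gives
$$\log\mathcal Z(\theta)\le\log(CN)+\log D(S)+\sum_{x\in S}\big(\log(Cr^2)+Y_r(x)\big).$$

The function $Y_r(0)$ is bounded, continuous and local, so $\mathbb E_dY_r(0)\to\mathbb EY_r(0)$. Lemma 3.1, Markov's inequality and Theorem 2.5 yield
$$F(\theta)\le\frac Cr\big(\log r+\mathbb EY_r(0)\big).$$
Since $\theta\in\mathcal K$, (6.3) gives $\mathbb EY_r(0)=o(r)$. Let $r\to\infty$. ∎

**Lemma 6.3.** *If $\theta\notin\mathcal K$, then $F(\theta)>0$.*

*Proof.* We insert a positive density of disjoint winding cycles into (3.2).

*Step 1: a local gain.* The vectors $e_j-m$ span the plane positively. After a cyclic relabeling, there are positive integers $q_1,q_2$ such that
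$$x=q_1(e_1-m)+q_2(e_2-m)\quad\text{satisfies}\quad\theta\cdot x>\gamma_0(x).$$

The sites of type 3 are the crossings of 1-lines with 2-lines. The coordinates $(n_1,n_2)$ identify them with a square lattice. From such a site $y$, follow the 1-line for $q_1$ crossings and then the 2-line for $q_2$ crossings. Call this path the *staircase* and its endpoint $\mathsf sy$. It changes $(n_1,n_2)$ by $(-q_2,q_1)$. By (6.1),
$$\mathsf sy-y=x/m_3+O\big(1+|h(\mathsf sy)-h(y)|\big).\tag{6.4}$$

Let $V(y)$ be the sum of $C_\theta-\log\omega$ along the staircase, where $C_\theta=\max_{j,k}|\theta_j-\theta_k|$. The maps to the next crossing preserve $\mathbb P^\circ=\mathbb P(\,\cdot\mid\iota(0)=3)$. Mass transport gives
$$\mathbb E[V(0);\,\iota(0)=3]=\sum_{j=1}^2q_j\,\mathbb E[C_\theta-\log\omega_j(0);\,\iota(0)\ne j].\tag{6.5}$$
The same identity holds under $\mathbb P_d$.

Replace $(q_1,q_2)$ by $k(q_1,q_2)$. The variables $V(0)/k$ are uniformly integrable, since they are built from averages of identically distributed integrable variables. Also
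$$\theta\cdot\mathsf s0-\tau(0,\mathsf s0)\ge-V(0).$$
By (6.2)–(6.4) and Fatou's lemma, the left side has positive $\mathbb P^\circ$-mean for large $k$. Fix such a multiple and rename it $(q_1,q_2)$.

If the staircase stays within distance $\rho$ of $y$, put
$$U(y)=\theta\cdot(\mathsf sy-y)+\log P_y^\omega(\text{reach }\mathsf sy\text{ while staying within distance }\rho\text{ of }y).$$
Otherwise put $U(y)=-V(y)$. The function $U+V$ is nonnegative, continuous, local, and increasing in $\rho$. So $\mathbb E^\circ U(0)>0$ for large $\rho$.

By (2.4) and (6.5), $\liminf N^{-1}\mathbb E_d\sum_yU(y)>0$. Since $U$ is bounded above,
$$\sum_{y:\,\iota(y)=3}U(y)\ge cN\tag{6.6}$$
with $\mathbb P_d$-probability bounded away from zero.

*Step 2: disjoint annuli.* Fix an integer $W$ that is large compared with $\rho,q_1,q_2$. Let
$$\Lambda=\mathbb Z(-q_2,q_1)+\mathbb Z(W,0).$$
A period $z\in d\mathbb L$ changes $n$ by $m_d\times z$. By (2.4), for large $d$ it changes $(n_1,n_2)$ by an element of $\Lambda$. So the sites of type 3 in $\mathbb T$ split into a bounded number of $\Lambda$-cosets. On the event (6.6), one coset has $\sum U\ge c'N$.

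On the lift of this coset, $q_1n_1+q_2n_2$ takes values in a progression with spacing $q_1W$. Around each value take the strip of half-width $q_1W/3$. These strips project to disjoint annuli $\mathcal A_a$. Each annulus contains one $\mathsf s$-orbit of the coset, and all the paths used to define $U$ on that orbit.

Let $\varpi$ be the homology class of the orbits. Start the walk on the orbit in $\mathcal A_a$. Let $\pi_a$ be the probability that it returns to its starting point with winding $\varpi$ before leaving $\mathcal A_a$. By the strong Markov property,
$$\prod_a\pi_ae^{\theta\cdot\varpi}\ge e^{c'N}.\tag{6.7}$$

*Step 3: cycles.* Run Wilson's cycle-popping algorithm [23] with root set $\mathcal A_a^c$. By [14, Theorem 5], the expected number of times that a cycle $\mathsf C$ is popped equals the probability that $\mathsf C$ is the only cycle, divided by the probability that there is none. This ratio is $w(\mathsf C)D(\mathcal A_a^c\cup\mathsf C)/D(\mathcal A_a^c)$.

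On the event defining $\pi_a$, loop erasure pops at least one cycle of class $\varpi$. Therefore
$$\sum_{\mathsf C\subset\mathcal A_a,\ [\mathsf C]=\varpi}w(\mathsf C)\frac{D(\mathcal A_a^c\cup\mathsf C)}{D(\mathcal A_a^c)}\ge\pi_a.\tag{6.8}$$

Let $o$ be a site outside all the annuli, and choose one cycle $\mathsf C_a$ in each annulus. Lemma 3.1(b) and the monotonicity in (3.1) give
$$D\Big(\bigcup_a\mathsf C_a\Big)\ge d^{-Cd}\,D\Big(\{o\}\cup\bigcup_a\mathsf C_a\Big)\ge d^{-2Cd}D_0\prod_a\frac{D(\mathcal A_a^c\cup\mathsf C_a)}{D(\mathcal A_a^c)}.$$
In (3.2), keep only the terms whose cycles are exactly the $\mathsf C_a$. By (6.7) and (6.8),
$$\mathcal Z(\theta)\ge d^{-2Cd}D_0\,e^{c'N}$$
with probability bounded away from zero. Lemma 3.1(c) and Theorem 2.5 give $F(\theta)\ge c'$. ∎

*Proof of Theorem 2.1.* Lemmas 6.2 and 6.3 give $\mathcal K=\{F=0\}=\mathcal O$. Hence $\gamma_0=\gamma$, and (6.3) is the claimed limit. The support function of a strictly convex body is $C^1$ away from the origin.

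By Theorem 2.4, $\gamma(\delta)=0$. As $v\to\pm\infty$, we have $\Theta(v)=2a/v+O(v^{-2})$, with $a=(a_j)$ from (2.1). So $\gamma(x)=0$ forces $a\cdot x=0$. By (2.1) this means $x\in\mathbb R\delta$. Finally, $\gamma(-\delta)>0$ because $\mathcal O$ has nonempty interior. ∎

*Proof of Corollary 2.3.* As $\zeta\to0$, uniformly in $v$,
$$\Theta_j(v)=-2\operatorname{Re}\frac{\zeta\bar\xi_j}{b+\mathrm iv}+O\Big(\frac{|\zeta|}{b^2}\Big).$$
The point $2/(b+\mathrm iv)$ runs over the circle with center $1/b$ and radius $1/b$. Thus
$$\gamma(x)=\frac{|\zeta||\hat x|-\operatorname{Re}(\zeta\bar{\hat x})}{b}+O\Big(\frac{|\zeta||\hat x|}{b^2}\Big).$$
Linearizing (2.1) gives
$$\pi\delta_j=\operatorname{Im}\big(\zeta\bar\xi_{j+2}-\zeta\bar\xi_{j+1}\big)+O(|\zeta|^2).$$
By the formula for the area of a triangle, $\hat\delta=2T\zeta/\pi+O(|\zeta|^2)$. Substitute this, together with $b=\log(1/\|\delta\|)+O(1)$. ∎
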